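\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}

\title{\'Etale and crystalline companions on singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deligne stated his conjecture on companions for normal varieties over a finite field of characteristic $p$. It is known for smooth varieties. We prove all six parts, for every $p$ and with either coefficient prime allowed to equal $p$, on normal varieties whose local fundamental groups have no quotient $\widehat{\ZZ}$. These include all varieties satisfying Serre's conditions $(R_2)$ and $(S_3)$, and all $F$-rational varieties. On an arbitrary normal variety we show that the obstruction to an \'etale or crystalline companion is unipotent; we do not show that it vanishes. The main step extends the algebraicity, purity and compatibility statements of the smooth case from Frobenius elements to monodromy along chains of subvarieties.
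\end{abstract}

\maketitle

\section{Introduction}

\subsection{The conjecture and its status}

Let $k$ be a finite field of characteristic $p$. A \emph{variety} is a separated scheme of finite type over $k$. For a prime $\ell$, an \emph{$\ell$-adic coefficient object} is a lisse Weil $\overline{\QQ}_\ell$-sheaf if $\ell\neq p$, and an overconvergent $F$-isocrystal with coefficients in $\overline{\QQ}_p$ if $\ell=p$. Fix embeddings of $\overline{\QQ}$ into $\overline{\QQ}_\ell$ and $\overline{\QQ}_{\ell'}$. An $\ell$-adic and an $\ell'$-adic object are \emph{companions} if their Frobenius polynomials at each closed point are the same element of $\overline{\QQ}[T]$.

The following is \cite[Conjecture~1.2.10]{De1}, with the crystalline case included as in \cite{Ke1}.

\begin{conj}\label{conj}
Let $X$ be a connected normal variety. Let $\calE$ be an irreducible $\ell$-adic coefficient object on $X$ whose determinant has finite order.
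\begin{enumerate}
\item[(i)] $\calE$ is pure of weight $0$.
\item[(ii)] Its Frobenius polynomials have coefficients in one number field.
\item[(iii)] Its Frobenius eigenvalues are units at the finite places not above $p$.
\item[(iv)] At places above $p$, their slopes have absolute value at most $\frac12\rank\calE$.
\item[(v)] For $\ell'\neq p$, it has an irreducible $\ell'$-adic companion with determinant of finite order.
\item[(vi)] The same holds for $\ell'=p$.
\end{enumerate}
\end{conj}

For curves this is due to L.~Lafforgue \cite{Laf} and Abe \cite{Abe}. For smooth $X$, parts (i)--(v) were proved by Deligne \cite{De2} and Drinfeld \cite{Dr} when $\ell\neq p$. Kedlaya \cite[Theorem~1.3]{Ke1} and Abe--Esnault \cite{AE} added the case $\ell=p$, and Kedlaya then proved (vi) in \cite{Ke2}.

Singularities matter only for (v) and (vi); see \cite{Cad}. Drinfeld showed that his method of patching along curves fails on normal surfaces \cite[\S6]{Dr}. For $\ell,\ell'\neq p$, Zheng \cite{Zh} proved (v) for quotient singularities. D'Addezio \cite{DA} proved it for certain contractions, such as that of a tree of curves. He also isolated the difficulty: if a sheaf is trivial on a reducible subvariety, Frobenius elements give no direct control of its companions around the cycles of the dual complex.

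\subsection{Companions on singular varieties}

For a closed point $x\in X$, let $U_x$ be the regular locus of the strict henselization of $X$ at $x$.

\begin{theorem}\label{T:main}
Suppose that, for every closed point $x$, the group $\pi_1(U_x)$ has no quotient isomorphic to $\widehat{\ZZ}$. Then all six parts of Conjecture~\ref{conj} hold, whether or not $\ell=p$. The hypothesis is satisfied if $X$ is $(R_2)$ and $(S_3)$, or if $X$ is $F$-rational.
\end{theorem}

Normality is the pair of conditions $(R_1)$ and $(S_2)$, so the conjecture holds once each index is raised by one.

For general $X$, we use a \emph{desingularizing cover}. By this we mean a proper surjection $f\colon Y\to X$ with geometrically connected fibers, where $Y$ is smooth and quasi-projective. Such covers always exist (Lemma~\ref{L:cover}). Fibers will mean geometric fibers over closed points, and \emph{constant} will mean geometrically constant.

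\begin{theorem}\label{T:normal}
Let $X$ and $\calE$ be as in Conjecture~\ref{conj}, and let $f$ be a desingularizing cover. Then $f^*\calE$ is irreducible, and (i)--(iv) hold. Let $\calE'$ be the $\ell'$-adic companion of $f^*\calE$, for any prime $\ell'$.
\begin{enumerate}
\item[(a)] On each fiber of $f$, the object $\calE'$ is a successive extension of constant objects.
\item[(b)] $\calE$ has an $\ell'$-adic companion if and only if $\calE'$ is constant on each fiber. This companion is then irreducible with determinant of finite order.
\item[(c)] $\calE'$ is constant on the fiber $Y_x$ if $H^1(Y_x,\FF_p)=0$, or if every positive power of Frobenius has distinct eigenvalues on $\calE_x$.
\end{enumerate}
\end{theorem}

By (c) and the Artin--Schreier sequence, the conjecture also holds if $X$ has a quasi-projective resolution $f$ with $R^1f_*\calO=0$. We fall short of the full conjecture, because we cannot exclude a nontrivial extension in (a). The simplest open case is a surface singularity resolved by a cycle of curves, at which Frobenius has a repeated eigenvalue.

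\subsection{From Frobenius elements to walks}

Both theorems come from a strengthening of the smooth case. Let $Y$ be smooth, connected and quasi-projective, with Frobenius endomorphism $F$. A \emph{step} from $y$ to $y'$ is a morphism $T\to Y_{\overline k}$, with $T$ smooth, connected and quasi-projective, together with points of $T$ above $y$ and $y'$. A \emph{walk} is a finite sequence of consecutive steps.

If $\calE$ is pure, the largest constant subobject $\calE^T$ of its pullback to $T$ is canonically a direct summand. So a step defines a map $\calE_y\to\calE^T\to\calE_{y'}$. Given a walk $\gamma$ from $y$ to $F^n(y)$, with $n\geq0$, we compose these maps with the Frobenius structure $\calE_{F^n(y)}\to\calE_y$. This gives an endomorphism $\Phi_\gamma$ of $\calE_y$. Empty walks give the usual Frobenius elements. We call $\gamma$ \emph{closed} if $n=0$.

\begin{theorem}\label{T:walk}
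Let $\calE$ be an irreducible coefficient object on $Y$ with determinant of finite order. Let $E$ be its field of Frobenius traces.
\begin{enumerate}
\item[(a)] The polynomial $\det(1-T\Phi_\gamma)$ lies in $E[T]$. It is the same for all companions of $\calE$, \'etale or crystalline.
\item[(b)] If $\calE$ is constant along each step of $\gamma$, the eigenvalues of $\Phi_\gamma$ have absolute value $1$ at every place not above $p$, finite or infinite.
\end{enumerate}
\end{theorem}

\subsection{Method}

The traces of closed walks, taken at all finite places at once, span a ring $R$ of adeles. We show that many elements of $R$ are squares in $R$ up to a global factor. Extracting square roots repeatedly then forces $R$ to consist of global numbers. This last step takes place above $2$. Thus for $p=2$ we need crystalline companions even for the \'etale statements.

Several ideas are borrowed. Square roots come from the fact that an isometry without eigenvalues $\pm1$ determines the discriminant of a quadratic space; compare \cite{Za}. We compute monodromy groups by Katz's method of moments \cite{Ka}. The link between semisimplicity and intersection forms is that of de Cataldo--Migliorini \cite{dCM}. The passage from adelic to global points is a finite descent argument in the spirit of \cite{Sto}. Finally, traces of walks are analogues, for coefficients not known to be motivic, of the intersection numbers of Andr\'e's motivated cycles \cite{And}.

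\section{Coefficient objects}

\subsection{Known results}

We use the following facts. Each holds in both the \'etale and the crystalline case.

\begin{enumerate}
\item[(K1)] On a smooth variety, Conjecture~\ref{conj} holds, and every object with algebraic Frobenius polynomials has companions for all $\ell'$. Companions are unique up to semisimplification, and their irreducible constituents correspond. Restriction to a dense open subset is fully faithful. See \cite{Ke1} and \cite[Theorems~0.1.1, 0.1.2]{Ke2}.

\item[(K2)] A pure object on a smooth variety is geometrically semisimple. The Frobenius eigenvalues on its largest constant subobject can be read from its $L$-function \cite[\S4.1]{Ke1}. Hence the rank of this subobject is the same for all companions. Geometric irreducibility also passes to companions, as does the existence of a symmetric pairing on a geometrically irreducible object.

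\item[(K3)] Coefficient objects on smooth varieties lie in a six-functor formalism with a perverse $t$-structure, trace maps and a trace formula. Proper direct images, smooth pullbacks and intermediate extensions preserve purity, and pure perverse objects are geometrically semisimple \cite{BBD,AC,Abe}. The six operations and intermediate extension preserve families having a common trace function with values in a given number field \cite{Fu}, \cite[\S4.3]{AC}. By (K1) and induction on supports, a trace function determines a class in the Grothendieck group.

\item[(K4)] Coefficient objects on arbitrary varieties, and their morphisms, satisfy descent for proper surjections \cite[\S1]{Zh}, \cite[Theorem~5.1]{Laz}.
\end{enumerate}

\begin{convention}
Through \S\ref{sec:rational}, smooth varieties are quasi-projective. Except where a particular power of Frobenius is involved, we enlarge $k$ freely. So connected varieties are geometrically connected, and chosen points are rational. We write $k_n$ for the extension of $k$ of degree $n$.
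\end{convention}

\begin{lemma}\label{L:curve}
Let $T$ be smooth and connected, with a lisse \'etale $\ell$-adic sheaf and a finite list of points, repetitions allowed. There is a smooth connected curve $C\to T$ with distinct points above the given ones, on which the sheaf has the same geometric monodromy.
\end{lemma}

\begin{proof}
Lift the points to distinct points of $T\times\AAA^2$. The Frattini subgroup of the monodromy group is open. Apply Bertini's theorem to the corresponding finite cover, as in \cite[Appendix~B]{EK}.
\end{proof}

By (K2), we may therefore replace a step by a curve with distinct end points, without changing its effect on any companion.

\subsection{Systems}

\begin{defn}
Fix a totally real number field $K$ and a finite place $\lambda_1\nmid p$. A \emph{system} on a smooth connected variety is a family $V=(V_\lambda)$ of coefficient objects over the fields $\overline{K}_\lambda$, indexed by all finite places of $K$. We require the $V_\lambda$ to have the same Frobenius polynomials, with coefficients in $K$. We also require them to be geometrically irreducible and pure of weight $0$, and to carry perfect symmetric pairings $\langle\ ,\ \rangle$.
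\end{defn}

The determinant of $V_\lambda$ has order at most $2$, so $V_\lambda$ is an \'etale sheaf for $\lambda\nmid p$. Constructions with $V$ are made for all $\lambda$ at once.

The trace of a closed walk on $V$ lies in $\prod_\lambda K_\lambda$. Indeed, by (K1), the object $V_\lambda$ is isomorphic to its conjugates under $\mathrm{Gal}(\overline{K}_\lambda/K_\lambda)$.

\section{Double covers of surfaces}

In this section we turn sections of $V$ along curves into cycle classes in a new system, whose monodromy we know.

\subsection{Frames}

Let $V$ be a system on $Y$. A \emph{configuration} is a finite family of smooth connected curves $C_i\to Y$, together with finitely many disjoint pairs $\{x,x'\}$ of points of $\coprod C_i$ having the same image. We call these pairs \emph{nodes}. Put $M_i=V^{C_i}$, and define a self-adjoint operator $A$ on $\bigoplus M_i$ by
\[
\langle Az,z'\rangle=\sum_{\{x,x'\}}\bigl(\langle z_x,z'_{x'}\rangle+\langle z_{x'},z'_x\rangle\bigr).
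\]

\begin{defn}
A \emph{frame} consists of a smooth projective surface $S$, a dense open $U$ with a map to $Y$, and a connected nodal curve $Z\subset S$. We require that $V|_U$ be geometrically irreducible and that $U$ contain the nodes and generic points of $Z$. We also impose two conditions.
\begin{enumerate}
\item[(F1)] On the strict henselization of $S$ at each point of $Z\setminus U$, there is a function $\xi$ restricting to a uniformizer of $Z$, such that $U=\{\xi\neq0\}$ and $V_{\lambda_1}$ is a pullback under $\xi$.
\item[(F2)] Each component $Z_i$ satisfies $e_i:=-Z\cdot Z_i\geq 2g_i+2v_i+1$. Here $g_i$ is the genus of its normalization $\overline C_i$, and $v_i$ is the number of points of $\overline C_i$ above nodes.
\end{enumerate}
The parts $C_i$ of the $\overline C_i$ above $U$ form a configuration. Put
\[
t_i=3e_i+v_i,\qquad \Delta=t-A,
\]
where $t$ acts on $M_i$ by $t_i$. For sets $I,I'$ of components, write $M_I=\bigoplus_{i\in I}M_i$ and $Z_I=\bigcup_{i\in I}Z_i$. Write $\Delta_{II'}$ for the corresponding block of $\Delta$.
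\end{defn}

By (F2), $Z$ is negative definite. We will use Artin's theorem that, over $\overline k$, a negative definite curve on a smooth projective surface can be contracted to give a normal projective surface \cite[Theorem~2.9]{Ar1}.

\begin{lemma}\label{L:frame}
After shrinking its curves and adding one more curve, with nodes joining it to the others, any configuration comes from a frame.
\end{lemma}

\begin{proof}
Add a curve from Lemma~\ref{L:curve} for $Y$, joined to each $C_i$ by one node. Glue to get a connected nodal curve, which we may take to be affine. Embed it in some $Y\times\AAA^N$. It lies on a smooth surface $U$ by \cite{AK}. Compactify and blow up, so that the closure $Z$ is smooth outside $U$.

Let $s\in Z\setminus U$, and choose $\xi$ restricting to a uniformizer of $Z$ at $s$. Blow up $s$, then the point of the strict transform of $Z$ above it, and so on. Eventually the complement of $U$ is locally $\{\xi=0\}$. The limit of the strictly local rings, with $\xi$ inverted, is henselian along the generic point of $Z$. So at some finite stage, the cover trivializing a residual representation of $V_{\lambda_1}$ is a pullback under $\xi$. This cover is again the complement of a regular divisor in a regular strictly local scheme. The monodromy on it is pro-$\ell$, where $\lambda_1\mid\ell$. Abhyankar's lemma now gives (F1).

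Blowing up general points of the $Z_i$ gives (F2).
\end{proof}

The proof can be run with any lisse \'etale sheaf in place of $V_{\lambda_1}$. The resulting frame then serves for every system whose $\lambda_1$-member lies, geometrically, in the Tannakian category generated by that sheaf.

\subsection{The system attached to a frame}

\begin{prop}\label{P:W}
Fix a frame and an integer $N_0$. There exist a system $W$ on an open subset $B$ of a vector space, and nonempty linear sections $B_I$ with $B_\emptyset=B$ and $B_{I\cup I'}=B_I\cap B_{I'}$, having the following properties.
\begin{enumerate}
\item[(a)] There are isomorphisms $c\colon M_I\to W^{B_I}$, compatible with enlarging $I$, such that $\langle cz,cz'\rangle=\langle\Delta z,z'\rangle$. Each $\Delta_{II}$ is invertible.
\item[(b)] The orthogonal complement $W_I$ of $c(M_I)$ in $W|_{B_I}$ has rank at least $N_0$. Its geometric monodromy group contains $\SO(W_I)$.
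\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: restriction to $Z$.} Let $\calK=j_{!*}(V|_U[2])[-2]$ on $S$. It has a perfect symmetric pairing with values in the unit object. We claim that its pullback to $\overline C_i$ is the middle extension of $V|_{C_i}$.

For $\lambda_1$, this follows from (F1). For any $\lambda$, the pullback of $\calK[1]$ is perverse, because $Z$ is a Cartier divisor and $\calK[2]$ has no quotient supported on it. By (K3), this pullback has the same constituents as the shifted middle extension. None of them is punctual, which proves the claim.

\emph{Step 2: intersection numbers.} Suppose that the curves $\overline C_i\to S$ lift to a smooth projective surface $S'$ over $S$. By Step 1, each $z\in M_i$ has a Gysin class $[z]\in H^2(S',\calK)(1)$. The Gysin map is obtained by tensoring the one for constant coefficients with $\calK$, so the usual intersection formulas apply. A transverse crossing above $U$ contributes the pairing of the two values. A common curve contributes $\langle z,z'\rangle$ times the degree of its normal bundle. In $S$ itself this degree is $-e_i-v_i$.

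Let $S'$ be the blowup of $S$ at $2e_i$ general points of each $Z_i$. The intersection form on $M_I$ is then $-\Delta_{II}$. Contract the strict transform of $Z_I$. The direct image of $\calK[2]$ is pure and self-dual. It is perverse because $\calK|_Z$ is a sheaf. So it is geometrically the sum of an intersection complex with full support and punctual objects. Only the punctual objects contribute to either side of
\[
H^2_{Z_I}(S',\calK)\longrightarrow H^2(Z_I,\calK),
\]
so this map is bijective. Up to twist, its source and target are $M_I$ and $M_I^\vee$, and the map is the intersection form. Hence $\Delta_{II}$ is invertible.

\emph{Step 3: a line bundle.} A line bundle on $Z$ of degree at least $2g_i+v_i+1$ on each $Z_i$ is very ample and has no $H^1$. By (F2), this applies to $\calO(-jZ-Z_I)|_Z$ for all $j\geq1$.

Let $S\to\overline S$ contract $Z$, and let $H$ be the pullback of an ample divisor. By the theorem on formal functions, the bundles $\calO(-jZ-Z_I)$ have no first direct image. So their sections on $Z$ lift to a neighborhood of $Z$. It follows that they are generated by sections relative to $\overline S$, and that $\calO(-Z)$ is relatively very ample.

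Fix a large even integer $d$, and put $L=\calO(nH-Z)$ with $n\gg0$. Then $L$ and all the $L^2(-Z_I)$ are very ample. Their sections take arbitrary values at any $d$ points of $S\setminus Z$. Moreover $L\cdot Z_i=e_i$.

\emph{Step 4: the family.} For $b=(f_1,f_2)\in H^0(L)\oplus H^0(L^2)$, let $S_b$ be the double cover
\[
w^2+f_1w+f_2=0
\]
inside the total space of $L$. It has the involution $w\mapsto-f_1-w$. Let $B$ be the open set where $f_1^2\neq4f_2$ and $S_b$ is smooth and transversal to the singular support of the pullback of $\calK_{\lambda_1}$. This singular support has dimension $3$ \cite{Bei,Bar}. Define $B_I$ by $f_2|_{Z_I}=0$.

We check that $B_I$ is nonempty. Above $S\setminus Z_I$ the equation takes arbitrary $1$-jets, so a dimension count gives transversality for general $b$. Above $Z_I$ the cover is \'etale, except at the zeros of $f_1$. For general $b$ these zeros are simple and lie at smooth points of $Z$ in $U$, where $df_2\neq0$. So $S_b$ is smooth and transversal there too.

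The total space of the family is smooth over $S$ and proper over $B$. Hence the anti-invariant part $\mathcal N$ of the direct image of $\calK$ on $B$ is pure and self-dual. For $\lambda_1$, transversality makes its cohomology sheaves lisse. Its stalks are the compactly supported cohomology of a quadratic twist of $\calK$ on the affine surface $\{f_1^2\neq4f_2\}$. By Artin vanishing and duality, $\mathcal N=W(-1)[-2]$ with $W$ lisse.

For any other $\lambda$, (K1) and (K3) show that $\mathcal N$ has the class of a companion of $W_{\lambda_1}(-1)$. Its perverse cohomology objects have distinct weights, so they cannot cancel. Hence $\mathcal N=W(-1)[-2]$ with $W$ a coefficient object in this case too. Equip $W$ with $-\frac12$ times the cup product.

\emph{Step 5: the classes.} For $b\in B_I$, the curve $Z_I$ has two lifts, $w=0$ and $w=-f_1$. Put $cz=[z]^+-[z]^-$. This is a morphism of coefficient objects on $B_I$, being dual to restriction to the two lifts.

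For general $b$, the two lifts of $\overline C_i$ cross transversally at the $e_i$ zeros of $f_1$. Each has normal degree $-2e_i-v_i$. By Step 2, the cup product of $cz$ and $cz'$ is $-2\langle\Delta z,z'\rangle$. So $c$ is injective with nondegenerate image. Its surjectivity will follow from (b).

\emph{Step 6: monodromy.} Embed $K$ in $\mathbb R$ and put $q=\#k_n$. Choose $b$ uniformly among the $k_n$-points of the vector space $\{f_2|_{Z_I}=0\}$. It lies in $B_I$ with probability tending to $1$ as $n\to\infty$. Let $1+\varepsilon_s$ be the number of rational points of $S_b$ above $s\in S(k_n)$. Then
\[
\tr(F_b\mid W)=q^{-1}\sum_s\varepsilon_s\tr(F_s\mid\calK).
\]
For $s\notin Z_I$, the $\varepsilon_s$ have mean $0$ and variance $1-q^{-1}$, and they are pairwise independent. Any $d$ of them with $s\notin Z$ are independent.

Split the sum into three parts.
\begin{itemize}
\item The points of $Z_I$ contribute $\tr(F^n\mid M_I)+O(q^{-1/2})$, unless $f_1$ vanishes on a component.
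\item On $U\setminus Z$ the traces are bounded, and the sum of their squares is asymptotic to $q^2$ by irreducibility. So the moments of this part up to order $d$ tend to those of a standard Gaussian.
\item There are $O(q)$ other points. Their traces are $O(1)$, with boundedly many exceptions of size $O(q^{1/2})$. So this part has variance $O(q^{-1})$.
\end{itemize}
Thus the bounded function $\tr(F_b\mid W_I)$ differs from the second part by a quantity tending to $0$ in probability. By uniform integrability, its moments of order less than $d$ have the Gaussian limits.

By the trace formula and purity, the geometric invariants of $W_I^{\otimes j}$ therefore have dimension $(j-1)!!$ for even $j<d$. For large $d$ this forces $\rank W_I\geq\max(N_0,9)$. In such a dimension, a reductive subgroup of the orthogonal group with the same eighth moment $105$ contains $\SO$, by Guralnick--Tiep \cite[Theorem~1.4]{GT}. This proves (b). The case $I=\emptyset$ shows that $W$ is a system.
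\end{proof}

\section{Square roots}

\subsection{Angles}

\begin{defn}
Let $V$ be a system on $Y$. Call a smooth connected $T\to Y$ \emph{simple} if $V^T$ has rank $1$, and the same holds on every connected finite \'etale cover of $T$. Take two simple varieties, with points having the same image in $Y$. Let $z_1,z_2$ be generators of their constant parts, evaluated at these points. We call
\[
u=\frac{\langle z_1,z_2\rangle^2}{\langle z_1,z_1\rangle\langle z_2,z_2\rangle}
\]
an \emph{angle}. Let $R$ be the $\QQ$-span of the angles of all systems on all varieties.
\end{defn}

An angle is the trace of a closed walk with two steps. External products show that a product of angles is an angle, and $1$ is an angle. So $R$ is a subring of $\prod_\lambda K_\lambda$.

\begin{lemma}\label{L:det}
In a frame, let $I,I'$ be disjoint, with $M_I$ and $M_{I'}$ of the same dimension $m$. Then $\det(\Delta_{II}^{-1}\Delta_{II'}\Delta_{I'I'}^{-1}\Delta_{I'I})$ is an angle.
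\end{lemma}

\begin{proof}
Apply Proposition~\ref{P:W} with $N_0>2m+2$. Then $\wedge^mW$ is a system. For this system, $B_I$ and $B_{I'}$ are simple, with constant parts $\wedge^mc(M_I)$ and $\wedge^mc(M_{I'})$. Their angle at a point of $B_{I\cup I'}$ is the given determinant.
\end{proof}

\begin{lemma}\label{L:walk}
The trace of a closed walk on a system lies in $R$.
\end{lemma}

\begin{proof}
Let the steps be curves $C_i$, for $i\in\ZZ/n$. Take a second copy $C_i'$ of each. Join the end point of $C_i$ to the starting point of $C'_{i+1}$. Also join $j$ further points of $C_i$ to the same points of $C_i'$. Extend this configuration to a frame, and let $I,I'$ be the two sets of copies.

The blocks $\Delta_{II}$ and $\Delta_{I'I'}$ are diagonal with integer entries. We have $\Delta_{I'I}=-(j+\Theta)$, where $\Theta\colon M_i\to M_{i+1}$ is evaluation at the junction followed by projection. By Lemma~\ref{L:det}, $\det(j+\Theta)^2\in R$ for all $j\geq0$. So the monic polynomial $\det(T+\Theta)^2$ has coefficients in $R$. Newton's identities give $\tr\Theta^n\in R$, and this is $n$ times the trace of the walk.
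\end{proof}

\begin{prop}\label{P:pfaffian}
Every angle $u$ is integral at almost all places. It has the form $dy^2$, with $y\in R$ and $d\in K$ totally positive.
\end{prop}

\begin{proof}
Represent $u$ by two curves $C_1,C_2$ joined by one node. Add a copy $C_3$ of $C_1$ joined to neither, extend to a frame, and apply Proposition~\ref{P:W}. If $W$ has even rank, replace it by $W_{\{3\}}$ and intersect all the $B_I$ with $B_{\{3\}}$. Then pass to the cover of degree at most $2$ which trivializes $\det W$.

We now have a system $W$ on a variety $B$, with monodromy $\SO(2h+1)$. We also have smooth connected subvarieties $B_1,B_2$ through a point $b_0$. On $B_i$ there is a section $z_i$ whose complement has monodromy $\SO(2h)$. After enlarging $k$, these groups are both the geometric and the arithmetic monodromy groups. The angle of $z_1$ and $z_2$ at $b_0$ is $u/t_1t_2$.

By equidistribution \cite[\S3.5]{De1}, after enlarging $k$ again, there are points $b_i\in B_i(k)$ with
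\[
d_i:=\det(F_{b_i}-F_{b_i}^{-1}\mid z_i^\perp)\neq0.
\]
The number $d_i\in K$ is totally positive, being a product of terms $|\alpha-\overline\alpha|^2$.

At $b_i$, the projector onto $z_i$ is a polynomial in Frobenius with coefficients in $K$. So for almost all $\lambda$ it preserves any monodromy-stable lattice, and it does so all along $B_i$. The trace of the product of the two projectors at $b_0$ is $u/t_1t_2$. This proves the first claim.

For the second, consider the system $W\boxtimes\wedge^hW\boxtimes\wedge^hW$ on $B^3$. Its constant part on the small diagonal is spanned by the determinant tensor $\tau$, since $\wedge^hW$ occurs once in $W\otimes\wedge^hW$. Let $G\subset B^2$ be the graph of Frobenius. The constant part on $B_i\times G$ is spanned by $z_i\otimes\varphi$, where $\varphi$ is the Frobenius structure of $\wedge^hW$. The diagonal, $B_1\times G$ and $B_2\times G$ form a closed walk, with junctions
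\[
(b_1,b_1,b_1),\qquad(b_0,b_1,b_1),\qquad(b_2,b_2,b_2).
\]
Its trace $y$ lies in $R$ by Lemma~\ref{L:walk}. As the three constant parts have rank $1$, the square $y^2$ is the product of the angles at the junctions. The middle angle is $u/t_1t_2$.

To compute the other two, take an orthonormal basis $(\epsilon_a)$ of $W_{b_i}$ and normalize $z_i$ to have length $1$. Then $\langle\tau,z_i\otimes\varphi\rangle$ is, up to sign, the volume of
\[
z_i\wedge\frac1{h!}\Bigl(\sum_a\epsilon_a\wedge F_{b_i}\epsilon_a\Bigr)^{h}.
\]
This is the Pfaffian of $F_{b_i}-F_{b_i}^{-1}$ on $z_i^\perp$, up to sign, and its square is $d_i$. The squared lengths of $\tau$ and $\varphi$ are positive integers depending only on $h$. Hence $y^2$ is a positive rational multiple of $d_1d_2u$.
\end{proof}

\subsection{Sums of angles}

The next proposition applies to polynomials in angles. It is essential that the bound on the coefficients decreases only polynomially with the degree.

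\begin{prop}\label{P:sum}
Given angles $u_1,\dots,u_s$, there is a constant $\kappa$ with the following property. Let $w\in\QQ[X_1,\dots,X_s]$ have degree at most $n\geq1$ in each variable. Suppose that the absolute values of its coefficients have sum at most $1/\kappa n$. Then $1-w(u_1,\dots,u_s)$ is invertible, and its inverse is a positive rational multiple of an angle.
\end{prop}

\begin{proof}
Implied constants will depend only on the data chosen to represent $u_1,\dots,u_s$.

\emph{Step 1: one node.} Let $u$ be the angle of $T_1,T_2$ for a system $V$ on $Y$. Choose a smooth connected curve $D$ with a free involution $\iota$. Let $\iota$ act on $Y\times Y\times D$, exchanging the first two factors. Then $V\boxtimes V$ descends to the quotient in two ways, which differ by a sign.

For either descent, $T_1\times T_2\times D$ is simple, with section $z=z_1\otimes z_2$. Take two of its points $x,x'$, whose first two coordinates are the given points and whose last coordinates are exchanged by $\iota$. They have the same image in the quotient, and $\langle z_x,z_{x'}\rangle=\pm u\langle z,z\rangle$.

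Apply Lemmas~\ref{L:curve} and~\ref{L:frame}. For each of the values $-1,u_1,\dots,u_s$, we obtain a frame with a simple component having a node which realizes that value. Take $n$ copies of each frame, indexed by a set $J$. Denote the data by $S_j,U_j,V_j,C_j,x_j,x_j'$, and the value by $a_j$.

We may assume $w\neq0$. Write
\[
w(u_1,\dots,u_s)=\frac1N\sum_{r=1}^{Q}\prod_{j\in J_r}a_j,\qquad J_r\subset J,\quad N\geq\kappa nQ,
\]
with $N$ an integer.

\emph{Step 2: a curve with many nodes.} The divisor $x_j-x_j'$ is torsion, since $k$ is finite. So there is a separable map $h_j\colon\overline C_j\to\PP^1$ with $h_j^{-1}(0)=\{x_j\}$ and $h_j^{-1}(1)=\{x_j'\}$. Let $\Sigma_j$ consist of $0$, $1$, the branch values and the image of $\overline C_j\setminus C_j$. We may assume $\infty\notin\Sigma_j$. We use the same map for all copies of a frame.

Choose a nonzero series $\theta(\sigma)\in\sigma\overline k[[\sigma]]$ such that substituting $\theta$ for the local coordinate splits each $h_j$ above $0$ and above $1$. By Krasner's lemma, there is an $e$ such that every series congruent to $\theta$ modulo $\sigma^e$ also splits them.

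Mark distinct points $\tau_r,\tau'_r\in\AAA^1$, for $1\leq r\leq Q$. Choose rational functions $\phi_j(\tau)$ of degree at most $2eQ+2$ with the following expansions to order $e$.
\begin{itemize}
\item At $\tau_r$, the expansion is $\theta(\tau-\tau_r)$.
\item At $\tau_r'$, it is $1+\theta(\tau-\tau_r')$ if $j\in J_r$, and $\theta(\tau-\tau_r')$ otherwise.
\end{itemize}
With the denominator fixed, the numerator can still take any $1$-jet at any unmarked point. Let $D_j$ be the set of unmarked points of $\phi_j^{-1}(\Sigma_j)$. For general choices, the $D_j$ are pairwise disjoint and $\phi_j$ is \'etale at $D_j$.

Let $\Gamma$ be the normalization of a component of
\[
\{(\tau,(c_j)) : h_j(c_j)=\phi_j(\tau)\text{ for all }j\}\subset\PP^1\times\prod_j\overline C_j,
\]
and let $\delta$ be its degree over $\PP^1$. It is \'etale over the complement of $\bigcup D_j$, including the marked points. Above $D_j$ it is locally isomorphic to $h_j$. Hence its genus is $O(\delta nQ)$, and its degree over each $\overline C_j$ is $O(\delta Q)$.

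Let $V=\boxtimes V_j$ on $\prod U_j$. We claim that its constant part on $\Gamma$ is spanned by $z=\otimes z_j$. It suffices to check this for $\lambda_1$. The sheaf $\phi_j^*h_{j*}V_j$ is ramified only at $D_j$, and $\PP^1$ is simply connected. So the inertia groups at $D_j$ generate its monodromy group, while acting trivially on the other such sheaves. The joint monodromy group is therefore the product of the separate ones. It follows that the monodromy of $\bigoplus V_j$ on $\Gamma$ contains a product of open subgroups of the monodromy groups on the $C_j$. As each $C_j$ is simple, the claim follows.

For each $r$, join the $\delta$ points above $\tau_r$ in pairs to those above $\tau'_r$. For this configuration, $A=2\delta N\,w(u_1,\dots,u_s)$.

\emph{Step 3: a frame with $t=2\delta N$.} Take a second copy $\Gamma'$ of $\Gamma$, without nodes of its own. Join $\mu\in\{1,2,3\}$ points of $\Gamma$ to the same points of $\Gamma'$. Then $v_\Gamma=2\delta Q+\mu$. Choose $\mu$ so that
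\[
e_\Gamma=(2\delta N-v_\Gamma)/3
\]
is an integer. Attach to $\Gamma'$ a curve from Lemma~\ref{L:curve} for $V$. We obtain a connected projective nodal curve $Z$ with a map $\psi\colon Z\to P=\prod S_j$.

Realize $Z$ as a fiber in a smooth projective surface, by smoothing its nodes. Blow up $e_\Gamma$ general points of $\Gamma$, and many points on the other two components. On the resulting surface $S_0$, the conormal bundle $\mathcal I$ of $Z$ has degree $e_\Gamma$ on $\Gamma$.

On $\Gamma$, the bundle $\psi^*T_P$ is filtered by line bundles of degree at least $-O(\delta Q)$. For large $\kappa$, the integer $e_\Gamma$ exceeds any prescribed multiple of $\delta nQ$. So (F2) holds, and
\[
H^1(Z,\psi^*T_P\otimes\mathcal I^{\otimes i})=0\qquad(i\geq1).
\]
Hence $\psi$ extends to the formal completion of $S_0$ along $Z$.

Contract $Z$ to a point. By Grothendieck's existence theorem, the extension is defined on the base change of $S_0$ to the complete local ring of that point. By Artin approximation \cite{Ar2}, $\psi$ then extends to the base change of $S_0$ to an \'etale neighborhood of the point. Compactify and resolve away from $Z$. This gives a smooth projective surface $S\supset Z$, with the same conormal bundle and with a map to $P$. Let $U$ be the preimage of $\prod U_j$.

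At a point of $\Gamma\setminus U$, exactly one coordinate leaves its $U_j$, and $\Gamma\to\overline C_j$ is \'etale there. So (F1) along $\Gamma$ is inherited from $S_j$. On the other two components we obtain (F1) by blowing up, as in Lemma~\ref{L:frame}. This does not affect $\Gamma$.

We now have a frame with $t_\Gamma=2\delta N$. Apply Lemma~\ref{L:det} to $\Gamma$ and $\Gamma'$. It shows that
\[
\frac{\mu^2}{2\delta N\,t_{\Gamma'}\,\bigl(1-w(u_1,\dots,u_s)\bigr)}
\]
is an angle.
\end{proof}

\section{Rationality and purity}\label{sec:rational}

\subsection{Infinite descent}

\begin{hypothesis}
In this subsection, assume that $K\subset R$.
\end{hypothesis}

For $x\in R$, let $\|x\|$ be the infimum of $\sum|c_i|$ over all expressions $x=\sum c_iu_i$ with $c_i\in\QQ$ and $u_i$ angles. This is a submultiplicative seminorm. So is the spectral radius $\rho(x)=\lim\|x^m\|^{1/m}$.

\begin{lemma}\label{L:sqrt}
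If $\rho(x)<1$, then $1-x=dy^2$ with $y\in R^\times$ and $d\in K$ totally positive.
\end{lemma}

\begin{proof}
Let $P_n$ be the Taylor polynomial of $(1-X)^{-1/2}$ of degree $n-1$. The coefficients of $P_n^2$ lie in $[0,1]$. So $(1-X)P_n^2=1-w_n$, where $w_n$ involves only $X^n,\dots,X^{2n-1}$ and has coefficients in $[-1,1]$.

Choose $m$ with $\|x^m\|<1$. Fix expressions for $x$ and $x^m$ in terms of angles, the second having $\sum|c_i|<1$. Write $x^j=(x^m)^{\lfloor j/m\rfloor}x^{j\bmod m}$. Then $w_n(x)$ is a polynomial of degree $O(n)$ in a fixed finite set of angles. The sum of the absolute values of its coefficients decreases exponentially with $n$.

For large $n$, Propositions~\ref{P:sum} and~\ref{P:pfaffian} give $(1-x)P_n(x)^2d'y'^2=1$, with $y'\in R$ and $d'$ totally positive. The lemma follows.
\end{proof}

\begin{prop}\label{P:RK}
We have $R=K$.
\end{prop}

\begin{proof}
For a positive integer $D$, put $L=K(\sqrt{-D})$. Let $G$ be the torus of elements of norm $1$ for $L/K$. Write an element of $G(R)$ as $v=c+s\sqrt{-D}$, and put $\operatorname{Re}v=c$.

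\emph{Step 1: halving.} Suppose that $\rho(c)<1$. By Lemma~\ref{L:sqrt}, $(1+c)/2=dy^2$. The element $\eta=(1+v)/2y$ has norm $d$ and real part $dy$, and $v=\eta^2/d$. So $d$ is a local norm at every finite place. It is also a norm at the real places, being totally positive. By Hasse's theorem, $d$ is the norm of some $\beta\in L$. Thus
\[
v=(\beta^2/d)\,v_1^2,\qquad\beta^2/d\in G(K),\quad v_1=\eta/\beta\in G(R).
\]
By weak approximation, we may take $\beta$ close to $\sqrt d$ at all infinite places. Then $(\operatorname{Re}v_1)^2$ is close to $dy^2=(1+c)/2$, within a fixed finite-dimensional $\QQ$-subspace of $R$. The seminorm $\rho$ is continuous on this subspace. So we can arrange $\rho(\operatorname{Re}v_1)<1$. Repeating the argument gives
\begin{equation}\label{eq:div}
v\in G(K)\,G(R)^{2^j}\qquad\text{for all }j.
\end{equation}

\emph{Step 2: ideles.} By Proposition~\ref{P:pfaffian}, elements of $G(R)$ are finite ideles of $L$. Let $h$ be the class number of $L$, and $m$ its number of roots of unity. The ideal $\mathfrak a$ of any $v\in G(R)$ satisfies $\mathfrak a\overline{\mathfrak a}=1$. So $\mathfrak a^{2h}$ has a generator $\beta\in G(K)$, unique up to a root of unity.

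The rule $v\mapsto(v^{2h}/\beta)^m$ is thus a homomorphism into the unit ideles, and it kills $G(K)$. If $v$ satisfies \eqref{eq:div}, its image is a $2^j$-th power for all $j$. Above a fixed place $\lambda_0\mid2$ of $K$, that image is then a root of unity of bounded order. Hence there is an integer $H>0$, depending only on $L$, with the following property:
\begin{equation}\label{eq:unit}
\text{for some }\beta\in G(K),\ v^H/\beta\text{ is a unit everywhere and equals }1\text{ at }\lambda_0.
\end{equation}

\emph{Step 3: conclusion.} Let $x\in R$. For large $t\in\QQ$, Lemma~\ref{L:sqrt} shows that
\[
v_t(x)=\frac{t+x\sqrt{-D}}{t-x\sqrt{-D}}
\]
lies in $G(R)$. Moreover $\rho(v_t(x)-1)\to0$ as $t\to\infty$. Multiplying by a fixed point $c_0+s_0\sqrt{-D}$ of norm $1$, with $c_0,s_0\in\QQ$ and $|c_0|<1$, puts us in the situation of Step 1. So \eqref{eq:unit} holds for $v_t(x)$ for all large $t$.

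In particular, $x_{\lambda_0}$ is algebraic over $L$. If $x'$ is a conjugate of it over $L$, then $v_t(x')^H=v_t(x_{\lambda_0})^H$ for infinitely many $t$. Comparing these rational functions of $t$ gives $x'=x_{\lambda_0}$. So $x_{\lambda_0}\in L$ for every $D$, and hence $x_{\lambda_0}\in K$.

Subtracting this element, we may assume $x_{\lambda_0}=0$. Suppose that $x_\lambda\neq0$ for some $\lambda$, lying above a prime $\ell$. Replace $x$ by a rational polynomial in $x$ without constant term, chosen so that $x_\lambda$ is very close to $1$. Choose $D$ so that $-D$ is a square in $\ZZ_\ell^\times$. Choose a large $t$ which is $\ell$-adically very close to $\sqrt{-D}$. Then $v_t(x)$ is not a unit above $\lambda$. But it equals $1$ at $\lambda_0$, so $\beta=1$ in \eqref{eq:unit}. This is a contradiction, so $x=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:walk}(a)}

We first make an orthogonal object from a geometrically irreducible $\calE$ of rank $r$. Let $\Omega\subset\AAA^3$ be the locus of distinct coordinates. Let $\mathfrak S_3$ act on $Y\times Y\times\Omega$, with transpositions exchanging the two copies of $Y$. Call the quotient $Y^\natural$.

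Let the transpositions exchange the summands of
\[
(\calE\boxtimes\calE^\vee)\oplus(\calE^\vee\boxtimes\calE),
\]
and let a $3$-cycle act on them by the two primitive cube roots of unity. The resulting object $\calE^\natural$ on $Y^\natural$ is geometrically irreducible. It is orthogonal for the pairing between the two summands. The construction commutes with taking companions.

Let $K$ be the trace field of $\calE^\natural\boxtimes\calE^\natural$. It is totally real, and the companions of this object form a system. For $y,y'\in Y^\natural(k_n)$, walk from $(y,y)$ to $(y',y')$ along the diagonal, and return along the graph of $F^n$. The trace of this walk is the Frobenius trace at $(y,y')$ divided by $(\rank\calE^\natural)^2$. So $K\subset R$ by Lemma~\ref{L:walk}, and $R=K$ by Proposition~\ref{P:RK}. Using walks in the first factor, we conclude that closed walks on $\calE^\natural$ have algebraic traces, equal for all companions.

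Now let $\gamma$ be a closed walk in $Y$. Follow it in the first factor of $Y\times Y\times\Omega$. Then move in $\Omega$ to the translate of the starting point by an even permutation. This is a closed walk in $Y^\natural$, with trace
\begin{equation}\label{eq:zeta}
r\bigl(\zeta\tr(\Phi_\gamma\mid\calE)+\zeta^{-1}\tr(\Phi_\gamma\mid\calE^\vee)\bigr).
\end{equation}
Here $\zeta$ is any cube root of unity. Varying $\zeta$ shows that $\tr\Phi_\gamma$ is algebraic and the same for all companions.

Next let $\gamma$ go from $y$ to $F^n(y)$, with $n>0$. On $Y\times Y$, follow $\gamma$ from $(y,y)$ to $(F^n(y),y)$. Continue along the graph of $F^n$ to $(y_0,y_0)$, where $y_0\in Y(k_n)$, and return along the diagonal. The trace on $\calE\boxtimes\calE^\vee$ is
\[
r^{-2}\tr(\Phi_\gamma)\tr(F_{y_0}^{-1}).
\]
For large $n$, irreducibility provides a $y_0$ with nonzero last factor. So $\tr\Phi_\gamma$ is algebraic and the same for all companions once $n$ is large.

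These conclusions extend to irreducible $\calE$. Indeed, $\tr\Phi_\gamma$ is the sum of the traces on the geometric constituents fixed by $F^n$, and these have determinants of finite order \cite[\S2.3]{Ke1}.

Finally, $\Phi_\gamma^j$ is attached to a walk from $y$ to $F^{nj}(y)$. Its traces for large $j$ determine $\det(1-T\Phi_\gamma)$. So this polynomial is algebraic and the same for all companions. It lies in $E[T]$, because $\calE$ is its own companion with respect to every element of $\mathrm{Gal}(\overline{\QQ}/E)$. \qed

\subsection{Proof of Theorem~\ref{T:walk}(b)}

Some power of $\Phi_\gamma$ is a commuting product of a Frobenius element and the operator of a closed walk with constant steps. So we may assume that $\gamma$ is closed. For every \'etale companion, $\Phi_\gamma$ then lies in the compact image of the geometric fundamental group. With (a), this settles the finite places.

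For the infinite places we may assume $\ell\neq p$. We claim that there is a constant $C$ such that
\begin{equation}\label{eq:bound}
|\tr(\Phi_\gamma\mid\calE_1)|\leq C\rank\calE_1
\end{equation}
in every complex embedding, for every geometric constituent $\calE_1$ of every $\Sym^j\calE$. Granting this, the series $\sum_j\tr(\Sym^j\Phi_\gamma)T^j$ converges for $|T|<1$. So the eigenvalues of $\Phi_\gamma$ have absolute value at most $1$. The same argument for $\calE^\vee$ gives equality.

To prove the claim, twist $\calE_1$ to have determinant of finite order, and consider the system attached to $\calE_1^\natural$. Realize the walk leading to \eqref{eq:zeta} by a chain of curves $C_1,\dots,C_m$ with $m\geq2$. The system is constant on each of them.

The diagonal of $Y$ gives a map $Y\times(\Omega/\mathfrak S_2)\to Y^\natural$. On its source, the constant part is spanned by $z=(\mathrm{id},\mathrm{id})$. Choose a curve $C_0$ there by Lemma~\ref{L:curve}, and use it to close the chain into a cycle $I$. Attach a copy of each $C_i$ to $C_i$ by one node at corresponding points, and extend to a frame. By the remark after Lemma~\ref{L:frame}, these choices can be made independently of $\calE_1$. One uses the direct image of $\overline{\QQ}_\ell\oplus\mathrm{pr}_1^*\calE$ on $Y^\natural$.

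By (a), $R=K$ for every $K$. So nonzero angles are totally positive, by Proposition~\ref{P:pfaffian}. Lemma~\ref{L:det}, applied to the cycle and its copies, shows that $\det\Delta_{II}$ is totally positive.

Let $(G_{ij})$ be the inverse of the positive definite tridiagonal matrix with diagonal $t_1,\dots,t_m$ and adjacent entries $-1$. Then $G_{1m}>0$. Eliminating the chain shows that $\det\Delta_{II}$ is a positive multiple of
\[
t_0-G_{11}-G_{mm}-G_{1m}\,\frac{\zeta\tr(\Phi_\gamma\mid\calE_1)+\zeta^{-1}\tr(\Phi_\gamma\mid\calE_1^\vee)}{\rank\calE_1}.
\]
The two traces are complex conjugates by (a), since $\calE_1^\vee$ is the companion of $\calE_1$ under complex conjugation. So the real part of $\zeta\tr(\Phi_\gamma\mid\calE_1)/\rank\calE_1$ is bounded above independently of $\calE_1$. The three values of $\zeta$ together give \eqref{eq:bound}. \qed

\section{Normal varieties}

In this section $X$ is connected and normal, and $k$ is fixed.

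\subsection{Descent}

\begin{lemma}\label{L:cover}
$X$ has a desingularizing cover.
\end{lemma}

\begin{proof}
By de Jong \cite{dJ}, there is an alteration $\widetilde X\to X$, with $\widetilde X$ smooth, connected and quasi-projective, and with the following property. A finite group $\Gamma$ acts on $\widetilde X$ over $X$, and $k(\widetilde X)^\Gamma$ is purely inseparable over $k(X)$. As $X$ is normal, $\Gamma$ permutes the connected components of each geometric fiber transitively.

By the Godeaux--Serre construction \cite{Se}, $\Gamma$ acts freely on a smooth projective variety $\Omega$ which is geometrically connected and simply connected. By Weil restriction we may take $\Omega$ over $k$. Put $Y=(\widetilde X\times\Omega)/\Gamma$.
\end{proof}

\begin{lemma}\label{L:descent}
Let $f\colon Y\to X$ be a desingularizing cover. Then $f^*$ is fully faithful. Its essential image consists of the objects which are constant on all fibers.
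\end{lemma}

\begin{proof}
A morphism between pullbacks is constant along each fiber. So its two pullbacks to $Y\times_XY$ agree at all closed points, and hence agree. It descends by (K4). Combining this with (K1), restriction from any normal variety to a dense open subset is fully faithful. For isocrystals, see also \cite{LZ}.

Now let $\calE'$ be constant on all fibers. For $y,y'$ in the same fiber, we get isomorphisms $\theta(y,y')\colon\calE'_y\to\calE'_{y'}$ satisfying the cocycle condition. By (K4), it suffices to show that they come from an isomorphism on $Y\times_XY$. By (K4) again, we may check this on a smooth alteration $T$ of each irreducible component. Let $p_1,p_2\colon T\to Y$ be the projections.

The points $p_1,p_2$ are joined by a chain of curves in the geometric generic fiber of $Y\times_XT\to T$. After a further alteration, the junctions are also morphisms $T\to Y$. So we may assume that there is just one curve. We then have a normal variety $\mathcal C$, a proper map $\pi\colon\mathcal C\to T$ and an $X$-morphism $\psi\colon\mathcal C\to Y$. The generic fiber of $\pi$ is a smooth geometrically connected curve, so all its fibers are connected. There are rational sections $\sigma_i$ with $\psi\sigma_i=p_i$.

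Over a dense open subset of $T$, the direct image $\pi_*\psi^*\calE'$ is a coefficient object and commutes with base change \cite[\S4.1]{Ke1}. As $\psi^*\calE'$ is constant on the fibers, it is a pullback over this open set. We obtain isomorphisms $\Theta_i\colon\psi^*\calE'\to\pi^*p_i^*\calE'$ which are the identity along $\sigma_i$. By full faithfulness, they extend to $\mathcal C$, and $\Theta_2\Theta_1^{-1}$ comes from an isomorphism $p_1^*\calE'\to p_2^*\calE'$ on $T$.

Given a point $t$ of $T$, choose $c_i$ above $t$ in the closure of $\sigma_i$. Then $\Theta_i$ is the identity at $c_i$. Since $\pi^{-1}(t)$ is connected, the value of our isomorphism at $t$ is $\theta(p_1(t),p_2(t))$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:normal}}

A subobject of $f^*\calE$ is constant on fibers, so it descends by Lemma~\ref{L:descent}. Hence $f^*\calE$ is irreducible. Parts (i), (iii) and (iv) are unchanged by taking powers of Frobenius, so they follow from the smooth case.

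Let $x\in X(k_n)$. Choose $y$ above $x$, and a walk $\gamma$ in the connected fiber $Y_x$ from $y$ to $F^n(y)$. On any object pulled back from $X$, the operator $\Phi_\gamma$ is Frobenius at $x$. So Theorem~\ref{T:walk}(a) gives (ii). It also shows that if $\calE'$ descends to $X$, the descended object is a companion of $\calE$. That object is irreducible with determinant of finite order, because its pullback is. Conversely, a companion of $\calE$ must pull back to $\calE'$. With Lemma~\ref{L:descent}, this proves (b).

For (a), choose a proper surjection $T\to Y_x$ with $T$ smooth. The connected components of the fiber powers of $T$ over $Y_x$ form a simplicial set. Its fundamental group $\Pi_x$ is finitely generated. By (K2), $\calE'$ is constant on each component of $T$. By (K4), $\calE'|_{Y_x}$ is therefore given geometrically by a representation of $\Pi_x$.

Each element of $\Pi_x$ acts through a closed walk whose steps are components of $T$. This walk acts trivially on $f^*\calE$. By Theorem~\ref{T:walk}(a), it acts unipotently on $\calE'$. By Kolchin's theorem, the filtration by successive invariants is exhaustive. It is stable under Frobenius, and this proves (a).

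A nontrivial finitely generated unipotent group in characteristic $0$ surjects onto $\ZZ$. Also, by descent, finite quotients of $\Pi_x$ define connected \'etale covers of $Y_x$. Therefore
\begin{equation}\label{eq:Zhat}
\text{if }\calE'|_{Y_x}\text{ is not constant, then }\pi_1(Y_x)\text{ surjects onto }\widehat{\ZZ}.
\end{equation}
This gives the first case of (c). In the second case, the image of $\Pi_x$ commutes with a power of Frobenius having distinct eigenvalues. It is then both diagonalizable and unipotent, hence trivial. \qed

\subsection{Proof of Theorem~\ref{T:main}}

Use the cover constructed in Lemma~\ref{L:cover}. Suppose that $\calE'$ is not constant on some $Y_x$, and base change to the strict henselization $X_{(x)}$. By \eqref{eq:Zhat} and proper base change, $\pi_1(Y_{(x)})$ surjects onto $\widehat{\ZZ}$.

Over a dense open subset $U'$ of $X_{(x)}$, the map $f$ is a smooth proper fibration with fiber $\Omega$, up to a universal homeomorphism. As $Y_{(x)}$ is normal and $\Omega$ is simply connected, we obtain a surjection $\chi\colon\pi_1(U')\to\widehat{\ZZ}$.

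A point of $\Omega$ gives a map $\widetilde X_{(x)}\to Y_{(x)}$, so $\chi$ becomes unramified on the alteration. The inertia groups at points of codimension $1$ thus have finite image under $\chi$. This image is trivial, because $\widehat{\ZZ}$ has no torsion. By Zariski--Nagata purity, $\chi$ factors through $\pi_1(U_x)$, contrary to the hypothesis. So $\calE'$ is constant on every fiber, and Theorem~\ref{T:normal} gives all six parts of the conjecture.

It remains to check the hypothesis in the two stated cases. We show that $H^1(U_x,\FF_p)=0$. By normality, $H^0(U_x,\calO)$ is the strictly henselian local ring. So the Artin--Schreier sequence identifies $H^1(U_x,\FF_p)$ with the Frobenius-fixed part of $H^1(U_x,\calO)$. The latter group is the second local cohomology of $\calO$ along the singular locus.

Under $(S_3)$, this local cohomology embeds in the sum of the groups $H^2_\eta(\calO_\eta)$, over the singular points $\eta$ of codimension $2$. Under $(R_2)$ there are no such points.

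If $X$ is $F$-rational, it is Cohen--Macaulay, so the same embedding applies. Moreover $H^2_\eta(\calO_\eta)$ has no nonzero proper Frobenius-stable submodule \cite{Sm}. A fixed class would generate a stable submodule of finite length, which is proper. So every fixed class is zero. \qed

\end{document}
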